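# Graded Tree Decompositions and Subgraph Isomorphism in Minor-Free Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract**

In the Subgraph Isomorphism problem one looks for copies of a *pattern graph* $P$ with $k$ vertices in a *host graph* $G$ with $n$ vertices. For hosts of bounded genus, Bonsma showed how to count the copies in time $2^{O(k)}\cdot n$, and how to list them. The algorithms subexponential in $k$ that were found later are superlinear in $n$. Beyond planar graphs they are also randomized, and they do not count.

We count the copies deterministically in time $2^{O(k/\log k)}\cdot n$, for every pattern and every host that excludes a fixed minor. Listing takes additional time $O(k)$ per copy. The main ingredient is an optimal pattern covering theorem: such a host has $2^{O(\sqrt k)}$ induced subgraphs of treewidth $O(\sqrt k)$, computable in time $2^{O(\sqrt k)}\cdot n$, such that every set of $k$ vertices lies in one of them.

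## 1 Introduction

Let $G$ be a *host graph* with $n$ vertices and $P$ a *pattern graph* with $k$ vertices. A subgraph of $G$ isomorphic to $P$ is called an *isomorph*. We consider the problems of detecting, counting and listing isomorphs. For planar hosts, Eppstein [14] gave an algorithm of complexity $2^{O(k\log k)}\cdot n$, which Dorn [10] improved to $2^{O(k)}\cdot n$. Bonsma [8] obtained the latter bound for counting in hosts of bounded genus. He also listed all $m$ isomorphs in additional time $mk^{O(1)}$, even for disconnected $P$.

Later work made the dependence on $k$ subexponential, but gave up linear time. Bodlaender, Nederlof and van der Zanden [7] introduced a dynamic program whose complexity is $2^{O(k/\log k)}n^{O(1)}$ on minor-free hosts of small treewidth. Fomin et al. [15] combined it with *pattern covering*. In an apex-minor-free graph, they sample an induced subgraph of treewidth $O(\sqrt k\log k)$ that contains any fixed *connected* set of $k$ vertices with probability $2^{-O(\sqrt k\log^2k)}n^{-O(1)}$.

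For planar hosts, Nederlof [22] counted arbitrary patterns deterministically in time $2^{O(k/\log k)}n^{O(1)}$. Bentert, Fomin and Golovach [4] solved the weighted planar problem in time $2^{O(k/\log k)}n^{2.49}$. Marx, Pilipczuk and Pilipczuk [21] treated disconnected patterns and arbitrary excluded minors. With success probability as in [15], they sample a subgraph that contains the pattern, and a tree decomposition of width $O(k\log k)$ with $O(\sqrt k\log^2k)$ pattern vertices in each bag. They leave counting for future work.

We prove the following for hosts that exclude any fixed minor. All our algorithms are deterministic.

- The isomorphs of any pattern can be counted in time $2^{O(k/\log k)}\cdot n$, and listed in additional time $O(km)$. For connected patterns of bounded degree, among others, the first bound improves to $2^{O(\sqrt k\log k)}\cdot n$ (Theorem 15).
- For $\sqrt k\le \ell\le k$, there are $2^{O(k/\ell)}k^{O(1)}$ induced subgraphs of treewidth $O(\ell)$ such that every set of at most $k$ vertices lies in one of them. They can be computed in time $2^{O(k/\ell)}k^{O(1)}\cdot n$ (Theorem 14).

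To our knowledge, both statements are new even for planar graphs. For $\ell=\lceil\sqrt k\rceil$, the second removes from the covering theorem of [15] the connectivity assumption, the restriction to apex minors, the randomness, the dependence on $n$, and all logarithmic factors. Grids show that the resulting bounds are optimal (Proposition 16).

We do not claim that the factor $2^{O(k/\log k)}$ is optimal. By [7], an improvement to $2^{o(k/\log k)}$ would give a subexponential algorithm for 3-SAT, but such algorithms have recently been announced (see the references of [1]). Nothing below depends on the Exponential Time Hypothesis.

**New techniques and overview of the paper** Section 3 gives a dynamic program that counts and lists isomorphs subject to a few side constraints. In Section 4 we introduce *graded tree decompositions*. Each vertex has an integer grade $j\ge0$, and contributes only $4^{-j}$ to the size of a bag. If the vertices of an isomorph have total grade $b$, then guessing $O(b)$ bits suffices to pass to a subgraph of small ordinary treewidth. This refines the idea, used in [22, 21], of large separators that contain few pattern vertices.

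In Section 5 we construct graded decompositions in which the average grade of every vertex is small. The construction takes linear time and does not use the graph minor structure theorem. In Section 6 we assign every small vertex set to exactly one of the resulting subgraphs, which makes counting possible. Section 7 contains further applications and two lower bounds.

## 2 Preliminaries

Graphs are finite and simple. See [9] for tree decompositions and parameterized complexity. Throughout, $h\ge3$ is fixed, $G$ is $K_h$-minor-free, and $k\ge2$. Hidden constants depend only on $h$, and logarithms have base 2. We use a RAM whose words can hold vertex names and memory addresses.

A vertex set is *connected* if it is non-empty and induces a connected graph. By $N(C)$ we denote the set of vertices outside $C$ that have a neighbor in $C$. For a numerical function $f$ on vertices, $f(C)=\sum_{v\in C}f(v)$.

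**Minor-free graphs** By Mader's theorem [20], there is an integer $d=d(h)\ge1$ such that every $K_h$-minor-free graph with $q$ vertices has at most $dq$ edges. Up to isomorphism there are $2^{O(q)}$ such graphs [2]. The following consequence of Mader's theorem is well known.

**Proposition 1** *Let $A$ be a vertex set in a $K_h$-minor-free graph, and let $C_1,C_2,\dots$ be disjoint connected sets that avoid $A$. At most $d|A|$ of them have more than $d$ neighbors in $A$. There are $O(|A|+1)$ distinct sets $N(C_i)\cap A$.*

*Proof:* If $q$ of the sets have more than $d$ neighbors in $A$, contracting them gives $(d+1)q\le d(q+|A|)$.

For the second claim, start with the edgeless graph on $A$. For each $i$ in turn, add an edge between two non-adjacent vertices of $N(C_i)\cap A$, if there are any. The result is a minor of the given graph, so at most $d|A|$ edges are added. Each set $N(C_i)\cap A$ that added no edge is a clique of the result. This graph is $2d$-degenerate, so it has at most $4^d|A|+1$ cliques. □

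**Elimination forests** An *elimination forest* of a graph is a rooted forest on its vertex set such that every edge of the graph joins an ancestor to a descendant. Each vertex counts as its own ancestor and descendant. The *depth* is the maximum number of ancestors of a vertex, and $D_v$ is the set of descendants of $v$. Every connected set has a *top*, that is, a member that is an ancestor of all members.

**Chopping** Consider a graph with positive rational edge lengths, and view its edges as closed segments. For rational $\delta>0$, a *$\delta$-chop* chooses a rational offset $\xi$ and a root vertex $x$ in each component. It then deletes every edge on which $\lfloor(\operatorname{dist}(x,\cdot)-\xi)/\delta\rfloor$ is not constant. Klein, Plotkin and Rao proved the next theorem for unit lengths. The form below follows by subdividing edges.

**Theorem 2 ([19])** *There is an integer $\rho=\rho(h)$ with the following property. After any $\rho$ successive $\delta$-chops of a $K_h$-minor-free graph, any two vertices in the same component are at distance at most $\rho\delta$ in the original graph.*

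## 3 A dynamic program for counting isomorphs in a cell

A *cell* of $G$ consists of a set $U\subseteq V(G)$, some *marked* subsets of $U$, and some inequalities of the form $\omega(Z)\ge0$ or $\omega(Z)>0$, where $\omega:V(G)\to\mathbb Z$. A set $Z$ *belongs to* the cell if $Z\subseteq U$, it meets every marked set, and it satisfies the inequalities. We require that there are $O(\sqrt k)$ marked sets and $O(\log k)$ inequalities, with coefficients of absolute value $k^{O(1)}$.

The *trace* of $Z$ records the values $\omega(Z)$ and which marked sets $Z$ meets. Sets of size at most $k$ have $2^{O(\sqrt k)}$ possible traces. The trace of a disjoint union is determined by the traces of its parts. Traces play the role of the monitors of [22].

Let $w=O(\sqrt k)$ be a bound on the bag size. For $S\subseteq V(P)$, two components $C,C'$ of $P-S$ are *equivalent* if some isomorphism from $P[S\cup C]$ to $P[S\cup C']$ fixes $S$ pointwise. Let $\sigma$ be the maximum of $\prod_j(m_j+1)$ over all $S$ with $|S|\le w$, where the $m_j$ are the sizes of the equivalence classes. Part (a) of the next lemma is the counting argument of [7].

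**Lemma 3** *(a) If $P$ is $K_h$-minor-free, then $\sigma\le2^{O(k/\log k)}$.*

*(b) If $P$ has maximum degree $\Delta$ and its components have $\tau$ isomorphism types, then $\sigma\le2^{\Delta w}(k+1)^\tau$.*

*Proof:* (a) Let $\varepsilon>0$ be a small constant. By Proposition 1, only $O(k/\log k)$ components of $P-S$ have more than $d$ neighbors or more than $\varepsilon\log k$ vertices. Each contributes a factor of at most 2.

The class of any other component $C$ is determined by $N(C)$, the unlabeled graph $P[C]$, and the edges between the two. There are $O(\sqrt k)$, $2^{O(\varepsilon\log k)}$ and at most $2^{d\varepsilon\log k}$ choices for these. For small $\varepsilon$ this gives $O(k^{3/4})$ classes, each contributing a factor of at most $k+1$.

(b) At most $\Delta w$ components of $P-S$ have a neighbor in $S$. The others form at most $\tau$ classes. □

**Theorem 4** *Suppose we are given a cell, and a tree decomposition of $G[U]$ with $O(n)$ nodes and bags of size at most $w=O(\sqrt k)$. The isomorphs whose vertex sets belong to the cell can be counted in time $k^{O(\sqrt k)}\sigma^{O(1)}n$. They can be listed in additional time $O(k)$ each.*

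*Proof:* Make the decomposition nice, with empty bags at the root and the leaves. For a node $x$, let $B_x$ be its bag, and let $F_x$ be the set of vertices forgotten at or below $x$. A *partial solution* at $x$ is a subgraph $H$ of $G[B_x\cup F_x]$ with no edge inside $B_x$. Its *signature* consists of

- the set $V(H)\cap B_x$,
- the class of $H$ under isomorphisms that fix this set pointwise, and
- the trace of $V(H)\cap F_x$.

We call $H$ and its signature *relevant* if there are a set $S\subseteq V(P)$, a union $A$ of components of $P-S$, and an isomorphism from $H$ to $P[S\cup A]-E(P[S])$ that maps $V(H)\cap B_x$ onto $S$. A relevant signature is determined by a partial map from $B_x$ to $V(P)$, the number of components that $A$ takes from each class, and a trace. So there are $k^{O(\sqrt k)}\sigma$ of them. They can be listed and compared using isomorphism tests on colored graphs with at most $k$ vertices, each taking time $2^{(\log k)^{O(1)}}$ [3].

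For every relevant signature we store the number of partial solutions that have it. Partial solutions decompose uniquely as follows.

- If $x$ introduces $v$, take a partial solution at the child, and possibly add $v$ as an isolated vertex.
- If $x$ forgets $v$, take a partial solution $H$ at the child. If $v\in V(H)$, add any set of edges of $G$ from $v$ to $V(H)\cap B_x$.
- If $x$ is a join node, take the union of partial solutions at the two children that use the same vertices of $B_x$.

In each case, the signatures of the parts and the choice made determine the new signature.

The parts of a relevant $H$ are relevant. Indeed, the part at a child $y$ contains all edges of $H$ incident with $F_y$. Hence the image of $V(H)\cap F_y$ in $P$ is a union of components of $P-S'$, where $S'$ is the image of $V(H)\cap B_y$. The tables can therefore be filled bottom-up by sums and products. At the root we add the entries with $H\cong P$ whose trace is accepted by the cell. All counts fit in $k^{O(1)}$ words, which gives the time bound.

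For listing, represent a partial solution at $x$ by its *atoms*, namely its edges and its vertices in $F_x$. Omit the zero entries. The computation then becomes a circuit whose gates represent non-empty families of sets of atoms. Its inputs are $\{\emptyset\}$ and families $\{\{e\}\}$ for atoms $e$. Its other gates are binary disjoint unions, and binary products of families over disjoint sets of atoms. All sets in the family of one gate have the same size. Replace every product with $\{\emptyset\}$ by its other factor.

Now evaluate the gates of the accepted root entries recursively, without memoization. Store a family as a linked list, and a set as a binary tree of pointers. An input or a union takes one step. A product takes one step per resulting set.

We claim that a gate with $m$ sets of size $a\ge1$ is evaluated in at most $2am-1$ steps in total. For inputs and unions the induction is immediate. For a product of gates with parameters $(a_1,m_1)$ and $(a_2,m_2)$, we have
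$$(2a_1m_1-1)+(2a_2m_2-1)+m_1m_2\le2(a_1+a_2)m_1m_2-1,$$
since $m_1m_2-1=m_1(m_2-1)+(m_1-1)$. An isomorph has at most $(d+1)k$ atoms, so generating and printing the isomorphs takes time $O(k)$ each. □

## 4 Graded tree decompositions and a bound for the number of subgraphs

**Definition 5** *A* graded tree decomposition *of a graph is a tree decomposition together with a* grade *$\gamma(v)\in\{0,1,2,\dots\}$ for every vertex $v$. Its* graded width *is the maximum of $\sum_{v\in B}4^{-\gamma(v)}$ over all bags $B$.*

As an example, bisect a square grid recursively. Give grade $j$ to the separating lines of length about $2^j\ell$, and grade 0 to all shorter lines. The graded width is $O(\ell)$. For $j\ge1$, the vertices of grade $j$ have density $O(2^{-j}/\ell)$. So the average grade is only $O(1/\ell)$, although the bags are large.

The next lemma shows that few subgraphs of small treewidth cover all sets of small total grade.

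**Lemma 6** *Let $s,b\le k^{O(1)}$ be positive integers. Suppose we are given a graded tree decomposition with $O(n)$ nodes, graded width at most $s$, and grades $O(\log k)$. In time $k^{O(1)}n$, the vertices of positive grade can be partitioned into* groups*, each consisting of vertices of one grade, so that the following holds.*

*Call a set $I$ of groups* cheap *if the grades of its groups sum to at most $b$. Let $U_I$ consist of the vertices in these groups and the vertices of grade 0. Then there are at most $(8e)^b$ cheap sets. For each of them, every bag contains at most $2s+b$ vertices of $U_I$.*

*Proof:* A bag contains at most $s4^j$ vertices of grade $j$. Going down from the root, greedily color the vertices of grade $j\ge1$ with $s4^j$ colors, so that vertices in a common bag get different colors. Merge these color classes into at most $b4^j$ groups, each made of at most $\lceil s/b\rceil$ classes.

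A cheap set $I$ has at most $b$ groups. So a bag contains at most $s+b\lceil s/b\rceil\le2s+b$ vertices of $U_I$. Writing $\|I\|$ for the sum of the grades of the groups in $I$, the number of cheap sets is at most
$$\sum_I8^{\,b-\|I\|}\le8^b\prod_{j\ge1}(1+8^{-j})^{b4^j}\le8^b\exp\Big(b\sum_{j\ge1}2^{-j}\Big)=(8e)^b.\qquad\square$$

## 5 Constructing graded tree decompositions

This section proves that, after a small deletion, every minor-free graph behaves like the grid in the example.

**Theorem 7** *Let $1\le\ell\le k$ be an integer. There are powers of two $M_1,M_2\le k^{O(1)}$ such that the following can be computed in time $k^{O(1)}n$: sets $X_1,\dots,X_{M_1}\subseteq V(G)$, and for each $z$, graded tree decompositions of $G-X_z$ with gradings $\gamma_{z,1},\dots,\gamma_{z,M_2}$. They satisfy:*

1. *Every vertex lies in fewer than $M_1/k$ of the sets $X_z$.*
2. *Every decomposition has $O(n)$ nodes, graded width $O(\ell)$, and grades $O(\log k)$.*
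3. *For all $z$ and all $v\notin X_z$, we have $\sum_i\gamma_{z,i}(v)=O(M_2/\ell)$.*

**First stage of the construction** We choose the sets $X_z$ so that $G-X_z$ has a shallow elimination forest. Distributions on such sets are known to exist [13, 18], but we need a short list of them in linear time. The proof combines repeated layering with a growing clique minor, in the spirit of [19, 12].

**Lemma 8** *In time $k^{O(1)}n$ one can compute sets $X_1,\dots,X_{M_1}$ as in property 1, and for each $z$ an elimination forest of $G-X_z$ of depth $k^{O(1)}$ in which all sets $D_v$ are connected.*

*Proof:* For $i=0,\dots,h-2$, let $L_i$ be the least power of two that is at least $2hkL_0\cdots L_{i-1}$. Put $M_1=L_{h-2}$.

A *job of rank $i$* is a connected set $W$ with non-empty subsets $A_1,\dots,A_i$, such that $G-W$ has disjoint, pairwise adjacent, connected sets $Y_1,\dots,Y_i$ with $A_j\subseteq N(Y_j)$. These sets form a $K_{i+1}$-minor together with $W$, so $i\le h-2$. We start with the components of $G$ as jobs of rank 0. Their *address* is the empty sequence.

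To process a job, choose $x\in W$. Let $Q_0=\{x\}$, and let $Q_j$ be a shortest path in $G[W]$ from $x$ to $A_j$. Let $Q=Q_0\cup\dots\cup Q_i$. Denote by $\alpha(v)$ and $\beta(v)$ the distances in $G[W]$ from $x$ and from $Q$.

For each $q\ge1$, put $A_{i+1}=\{v\in W:\beta(v)=q\}$, and consider the components $W'$ of the graph induced by $\{v\in W:q\le\beta(v)<q+L_i\}$. If $W'$ meets all of $A_1,\dots,A_{i+1}$, create a child job $W'$ with the subsets $A_j\cap W'$. It is a job of rank $i+1$, because we may take $Y_{i+1}=\{v\in W:\beta(v)<q\}$. Its address is that of its parent, followed by $q\bmod L_i$.

By induction, jobs with the same address are disjoint. So a vertex lies in at most $L_0\cdots L_{i-1}$ jobs of rank $i$, and all jobs are processed in time $k^{O(1)}n$.

Put $v$ into $X_z$ if, in some job of some rank $i$ that contains $v$, we have $\alpha(v)\equiv z$ or $\beta(v)\equiv z\pmod{L_i}$. The fraction of indices $z$ for which this happens is at most $\sum_i2L_0\cdots L_{i-1}/L_i<1/k$.

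In each job of rank $i$, give every $v\in Q_j$ the *tag* (address, $j$, $\alpha(v)\bmod L_i$). There are $k^{O(1)}$ possible tags. We claim that in every connected set $F$ avoiding $X_z$, some tag occurs on exactly one vertex.

Take a created job of maximum rank $i$ such that $F\subseteq W$ and $F$ meets every $A_j$. The values of $\alpha$ on $F$ form an interval of fewer than $L_i$ integers, since they avoid one residue. The same holds for $\beta$. If $F$ missed $Q$, then a child with $q=\min_{v\in F}\beta(v)$ would contradict the choice of the job. So $F$ contains a vertex $v$ of some $Q_j$. Any vertex of $F$ that shares the corresponding tag with $v$ received it in the same job. It thus lies on the same shortest path $Q_j$ and has the same value of $\alpha$, so it equals $v$. This proves the claim.

In each component of $G-X_z$, take a vertex with a unique tag as the root, delete it, and recurse. That tag does not occur again below this vertex. So the depth is at most the number of tags. Each level takes time $k^{O(1)}n$. □

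Fix a power of two $t$ with $2\le t\le k^{O(1)}$ that bounds these depths, and put $\eta=t^{-2}$.

**Second stage of the construction** We split $G-X_z$ into pieces whose size does not depend on $n$. Neighborhoods are now taken in $G-X_z$.

Call $v$ *thin* if $|N(D_v)|\le d$. In particular, roots are thin. The *piece* of a thin vertex $r$ is the set $R$ of vertices whose nearest thin ancestor is $r$. Apply Proposition 1 to the set of ancestors of a vertex and the subtrees of its children. It shows that at most $dt$ of the children are not thin. Hence $|R|\le(dt)^t$.

The set $D_r\setminus R$ is the disjoint union of the sets $D_u$, where $u$ is thin and has its parent in $R$. Start with $G[R]$, and for each distinct set $N(D_u)\cap R$ add one new vertex with this neighborhood. Call the resulting graph $J$. The new vertices are *stubs*, and the vertices of $R$ are *real*. Then:

- $J$ is $K_h$-minor-free, and has an elimination forest of depth at most $t$.
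- The stubs are pairwise non-adjacent and have degree at most $d$.
- The number $\nu$ of vertices of $J$ satisfies $\log\nu\le k^{O(1)}$.

The first property holds because each stub is a contracted set $D_u$, and can take the place of $u$ in the forest. The last follows from Proposition 1. We call any graph with these properties a *piece graph*. Subgraphs of piece graphs are piece graphs.

The sets $N(D_v)$ have size at most $t$ and can be computed bottom-up. So the graphs $J$ for all pieces are built in time $k^{O(1)}n$. Their total size is $O(n)$.

**Third stage of the construction** Let $J$ be a piece graph with real vertices $R$. For a positive integer $L\le k^{O(1)}$, a *cost function of order $L$* is a function $c:R\to[\eta,1]$, whose values are powers of two, with
$$\sum_{v:\,c(v)>\eta}c(v)^{3/2}\le L^2.$$
The number of vertices of cost $\eta$ is not restricted. We show that $J$ has balanced separators of cost $O(L)$.

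A *routing* assigns to every ordered pair $u,v\in R$ a random object $Q(u,v)$, which is either empty or a path from $u$ to $v$. The first half of the next proof is the crossing argument of Biswal, Lee and Rao [5].

**Lemma 9** *There is a rational $\varepsilon=\varepsilon(h)\in(0,1)$ with the following property. Let $c$ have order $L$, and put $\lambda=\varepsilon/L$. Draw $u,v$ independently from a distribution $\mu$ on $R$, and let $Q=Q(u,v)$ for some routing. If $\Pr[Q\ne\emptyset]\ge1/4$, then $\Pr[x\in Q]>\lambda c(x)$ for some $x\in R$.*

*Proof:* Let $p$ be the probability that two independent copies of $Q$ share a vertex. We first bound $p$ from below.

Draw vertices $u_1,\dots,u_h$, and a vertex $v_e$ for each 2-subset $e$ of $\{1,\dots,h\}$, independently from $\mu$. For $i\in e$, let $Q_{i,e}$ be a fresh sample of $Q(u_i,v_e)$. Write $q(u,v)=\Pr[Q(u,v)\ne\emptyset]$. The probability that all $Q_{i,e}$ are non-empty is at least
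$$\mathbb E\prod_{i=1}^h\prod_eq(u_i,v_e)\ge(\mathbb E\,q)^{h\binom h2}\ge4^{-h^3},$$
by two applications of Jensen's inequality.

Suppose they are all non-empty, and that $Q_{i,e}$ and $Q_{i',e'}$ are disjoint whenever $i\ne i'$ and $e\ne e'$. Let $e=\{i,j\}$ with $i<j$. Then $u_j\notin Q_{i,e}$, since $u_j$ lies on some $Q_{j,e'}$ with $e'\neq e$. Shorten $Q_{j,e}$ so that it ends just before it first meets $Q_{i,e}$. After doing so for every $e$, the sets $\bigcup_{e\ni i}Q_{i,e}$ form a $K_h$-minor, which is impossible. Each of the fewer than $h^4$ pairs assumed disjoint consists of two independent copies of $Q$. Hence $p\ge4^{-h^3}/h^4$.

Now let $g(x)=\Pr[x\in Q]/\lambda$ for each vertex or edge $x$. Assume for a contradiction that $g\le c$ on $R$. Let $A$ be the set of vertices with $g>d\eta$.

A path through a stub $x\in A$ uses one of its at most $d$ edges. So we can assign $x$ to a neighbor $u$ with $g(x)\le d\,g(ux)\le d\,c(u)$, and then $c(u)>\eta$. A path uses at most two edges at $u$, so the $g$-values of the stubs assigned to $u$ sum to at most $2d\,c(u)$. Counting the real vertices of $A$ as well, we get
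$$\sum_{x\in A}g(x)^{3/2}\le(1+(2d)^{3/2})L^2.$$
Since $t^{-2}<g\le d$ on $A$, it follows that $\sum_{x\in A}g(x)^2=O(L^2)$ and $g(A)=O(tL^2)$. In particular, independent copies $Q,Q'$ meet in $A$ with probability $O(\lambda^2L^2)$.

Suppose they meet outside $A$. Then a component of $Q-A$ meets a component of $Q'-A$, so the top of one is an ancestor of the top of the other. The expected number of components of $Q-A$ is at most $1+\lambda g(A)$. The top of each has at most $t$ ancestors, and each ancestor outside $A$ lies on $Q'$ with probability at most $\lambda d\eta$. By symmetry,
$$p\le O(\lambda^2L^2)+2\,(1+\lambda g(A))\,t\lambda d\eta=O(\lambda^2L^2+\lambda)=O(\varepsilon).$$
For small $\varepsilon$ this contradicts the lower bound. □

To find a separator we use multiplicative weights, as in flow algorithms such as [17].

**Lemma 10** *There is a constant $\kappa=\kappa(h)$ with the following property. Let $c$ have order $L$, and let $\mu$ assign non-negative integer weights of $k^{O(1)}$ bits to $R$. In time $k^{O(1)}\nu$ one can find $S\subseteq R$ with $c(S)\le\kappa L$ such that every component of $J-S$ has at most half of the total weight.*

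*Proof:* If $\mu=0$, take $S=\emptyset$. Otherwise normalize $\mu$ to a distribution. Let $\lambda$ be as in Lemma 9, and put $\delta=\lambda/(8\rho+4)$. We maintain numbers $\phi(v)$ for $v\in R$, initially 1, and proceed in rounds.

In each round, put $y(v)=\phi(v)/(c(v)\phi(R))$ for real $v$, and $y(v)=0$ for stubs. Thus $\sum_{v\in R}c(v)y(v)=1$. Give each edge $uv$ the length $(y(u)+y(v))/2$, which is positive. Start with the whole graph $J$ and $S=\emptyset$, and perform $\rho$ successive $\delta$-chops. In each chop, add $v$ to $S$ if the interval
$$\big(\operatorname{dist}(x,v)-y(v)/2,\ \operatorname{dist}(x,v)+y(v)/2\big]$$
meets $\xi+\delta\mathbb Z$, where $x$ is the root of the current component of $v$.

A uniformly random offset adds $v$ with probability at most $y(v)/\delta$. So by sorting the interval ends modulo $\delta$, we find an offset that adds cost at most $1/\delta$. Altogether $c(S)\le\rho/\delta=O(L)$. The set $S$ contains no stub, it contains an end of every deleted edge, and it contains every $v$ with $y(v)\ge\delta$.

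If every component of $J-S$ has weight at most $1/2$, return $S$. Otherwise let $C$ be a heavier component, and compute a shortest path tree in $J$ from a vertex of $C$. Route every pair of real vertices of $C$ along this tree, and give all other pairs the empty path. By Theorem 2, each of these paths has length at most $2\rho\delta$. So its $y$-values sum to at most $(2\rho+1)\delta=\lambda/4$.

Let $f(v)$ be the probability that $v$ lies on the path of a pair drawn independently from $\mu$. These values are computed from the weights of the subtrees, and they satisfy $\sum_vy(v)f(v)\le\lambda/4$. Multiply each $\phi(v)$ by $1+\eta f(v)/c(v)$, and start the next round. This multiplies $\phi(R)$ by at most $1+\eta\lambda/4$.

Suppose that $T=\lceil2\log(2\nu)/(\eta\lambda)\rceil$ rounds fail, and let $\bar f$ be the average of their functions $f$. Since $1+a\ge2^a$ for $0\le a\le1$, every $v\in R$ satisfies
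$$2^{\eta T\bar f(v)/c(v)}\le\phi(v)\le\nu\,2^{\eta T\lambda/2}.$$
So $\bar f\le\lambda c$ on $R$. The uniform mixture of the $T$ routings gives a non-empty path with probability more than $1/4$. This contradicts Lemma 9.

Hence there are $k^{O(1)}$ rounds. Each uses $O(\nu\log(2\nu))$ operations on rationals with $k^{O(1)}$ bits. □

We now apply these separators recursively. The bases $4<6<8$ are chosen so that the losses on different scales form a geometric series, as in Frederickson's divisions [16]. A graded tree decomposition of $J[R]$ is *admissible* if it has $O(\nu)$ nodes, graded width $O(\ell)$ and grades at most $\log t$, and the neighborhood of every stub lies in some bag.

**Lemma 11** *Given integers $0\le a(v)\le k^{O(1)}$ for $v\in R$, one can compute in time $k^{O(1)}\nu$ an admissible decomposition with*
$$\sum_{v\in R}6^{a(v)}\gamma(v)=O(1/\ell)\cdot\sum_{v\in R}6^{a(v)}.$$

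*Proof:* Choose an integer $s=O(\ell)$ such that $3\kappa L\le s$ for $L=\lceil\sqrt{\ell^2+2s}\,\rceil$. For an integer $\theta\ge0$, define
$$j_\theta(v)=\max\{0,\theta-a(v)\},\qquad\Phi_\theta(C)=\sum_{v\in C\cap R}8^{-j_\theta(v)}.$$

A *task* is a connected set $C$ of ungraded vertices that contains a real vertex, such that all vertices of $N(C)$ are real and already graded, and $\sum_{v\in N(C)}4^{-\gamma(v)}\le2s$. The initial tasks are the components of $J$ that contain real vertices.

To process $C$, let its *threshold* $\theta$ be the least non-negative integer with $\Phi_\theta(C)\le\ell^2$. Let $J_C$ consist of the vertices $C\cup N(C)$ and the edges incident with $C$. Put
$$c(v)=4^{-\gamma(v)}\ \text{ on }N(C),\qquad c(v)=4^{-\min\{j_\theta(v),\,\log t\}}\ \text{ on }C\cap R.$$
This is a cost function of order $L$ on $J_C$. Apply Lemma 10 to $J_C$ three times, with the following weights (zero elsewhere, and scaled to integers):

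- $8^{-j_\theta}$ on $C\cap R$,
- $1$ on $C\cap R$,
- $c$ on $N(C)$.

Let $S$ be the union of the three separators, so that $c(S)\le s$. Give each $v\in S\cap C$ the grade $\min\{j_\theta(v),\log t\}$. The bag of $C$ is $N(C)\cup(S\cap C)$. The children of $C$ are the components of $J[C\setminus S]$, except those that are a single stub.

A child $C'$ is again a task. Indeed, $N(C')\setminus S$ is a subset of $N(C)$ that lies in one component of $J_C-S$. It therefore has cost at most $s$, as does $N(C')\cap S$.

A real vertex $v$ occurs in the bag of the task that grades it, and in the bags of those descendants of that task to which it is adjacent. These tasks form a subtree. An edge of $J[R]$ lies in the bag of the task that grades its later end. The neighborhood of a stub lies in the bag of the last task that contains the stub. Joining the roots arbitrarily, we obtain a decomposition of graded width at most $3s$.

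Every task grades at least one vertex, and each child has at most half as many real vertices as its parent. So there are at most $\nu$ tasks, on at most $1+\log\nu$ levels. The graphs $J_C$ on one level have total size $O(\nu)$. This proves admissibility and the time bound.

It remains to bound the weighted sum of the grades. A task with threshold 0 assigns only grade 0. Consider a task with threshold $\theta>0$, and a vertex $v$ that it grades, with $j=j_\theta(v)\ge1$. Since $j\le(3/2)^j$,
$$6^{a(v)}\gamma(v)\le6^{\theta-j}j\le6^\theta4^{-j}\le6^\theta c(v).$$
So the task contributes at most $6^\theta s$ to the sum.

Every task $C$ with threshold $\theta>0$ has $\ell^2/8<\Phi_\theta(C)\le\ell^2$, because $\Phi_{\theta-1}\le8\Phi_\theta$. Its children have at most half its value of $\Phi_\theta$. So a vertex lies in at most three tasks with threshold $\theta$, and there are at most $24\,\Phi_\theta(R)/\ell^2$ such tasks. Therefore
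$$\sum_{v\in R}6^{a(v)}\gamma(v)\le\frac{24s}{\ell^2}\sum_{v\in R}\sum_{\theta\ge1}6^\theta8^{-j_\theta(v)}\le\frac{24s}{\ell^2}\Big(\sum_{i\ge0}6^{-i}+\sum_{j\ge1}(3/4)^j\Big)\sum_{v\in R}6^{a(v)}.$$
Both series converge, and $s=O(\ell)$. □

A second use of multiplicative weights turns this weighted average into a bound for each vertex.

**Lemma 12** *Let $M$ be a positive integer with $\ell\log t\log\nu\le M\le k^{O(1)}$. In time $k^{O(1)}\nu$ one can compute $M$ admissible decompositions such that the $M$ grades of each real vertex sum to $O(M/\ell)$.*

*Proof:* Let $\Gamma(v)$ be the sum of the grades of $v$ in the decompositions computed so far, and let $\psi(v)=6^{\Gamma(v)/\log t}$. Compute the next decomposition by Lemma 11, with $a(v)=\lfloor\Gamma(v)/\log t\rfloor$. As $6^{a(v)}\le\psi(v)\le6^{a(v)+1}$, its grading satisfies $\sum_v\psi(v)\gamma(v)=O(\psi(R)/\ell)$.

Since $6^x\le1+5x$ for $0\le x\le1$, this step multiplies $\psi(R)$ by at most $1+O(1/(\ell\log t))$. After $M$ steps we have $\psi(v)\le\nu\exp(O(M/(\ell\log t)))$ for every $v$. Hence $\Gamma(v)\le\log t\log\nu+O(M/\ell)=O(M/\ell)$. □

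*Proof of* Theorem 7: Take the sets $X_z$ from Lemma 8. Let $M_2\le k^{O(1)}$ be a power of two for which Lemma 12 applies to the graphs of all pieces. For each $z$ and $i$, we combine the $i$-th decompositions of the pieces of $G-X_z$.

If $R$ is the piece of $r$, add $N(D_r)$ to all of its bags. This raises the graded width by at most $d$. Let $u$ be a thin vertex with parent in $R$. Since $N(D_u)\subseteq R\cup N(D_r)$, and $N(D_u)\cap R$ is the neighborhood of a stub, some bag now contains $N(D_u)$. Attach the decomposition of the piece of $u$ to this bag. Finally, join the trees of different components arbitrarily.

Every edge whose lower end is in $R$ has its upper end in $R\cup N(D_r)$, so it lies in a bag. Every decomposition is attached along a bag that contains all vertices it shares with the pieces above it. So the result is a tree decomposition of $G-X_z$. Each vertex keeps the grade it has in its own piece, and properties 2 and 3 follow from Lemma 12. □

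## 6 Summary of the algorithm for minor-free graphs

By averaging, every set of $k$ vertices has small total grade in one of the decompositions of Theorem 7. For counting we must single out one such decomposition, by a rule that the dynamic program can check. Binary search provides this rule, and replaces the inclusion-exclusion of [22].

**Lemma 13** *Let $M$ be a power of two, and let $p_1,\dots,p_M:V(G)\to\{0,\dots,q\}$. There are $M$ systems of $\log M$ inequalities $\omega(Z)\ge0$ or $\omega(Z)>0$, with integer coefficients of absolute value at most $qM$, such that every $Z\subseteq V(G)$ satisfies exactly one system. If it satisfies the $i$-th, then $p_i(Z)\le\frac1M\sum_jp_j(Z)$.*

*Proof:* Start with the interval $\{1,\dots,M\}$. Repeatedly replace it by the half on which $\sum_jp_j(Z)$ is smaller, preferring the first half in case of a tie. The average over the interval never increases. The $i$-th system consists of the $\log M$ comparisons that lead to $i$. □

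**Theorem 14** *Let $h$ be a constant, let $G$ be a $K_h$-minor-free graph on $n$ vertices, and let $\ell$ be an integer with $\sqrt k\le\ell\le k$. In deterministic time $2^{O(k/\ell)}k^{O(1)}\cdot n$ one can compute $2^{O(k/\ell)}k^{O(1)}$ cells such that every set of at most $k$ vertices belongs to exactly one of them. Each cell comes with a tree decomposition of its graph $G[U]$, of width $O(\ell)$ and with $O(n)$ nodes.*

*Proof:* Apply Theorem 7. Apply Lemma 13 to the indicator functions of the sets $X_z$, which gives systems $\mathcal S_z$. For each $z$, apply it again to the gradings $\gamma_{z,i}$, extended by zero on $X_z$. This gives systems $\mathcal S_{z,i}$.

Let $|Z|\le k$. There is exactly one pair $(z,i)$ such that $Z$ satisfies both $\mathcal S_z$ and $\mathcal S_{z,i}$. By property 1 we have $|Z\cap X_z|<1$, so $Z$ avoids $X_z$. By property 3 we have $\gamma_{z,i}(Z)\le b$, for a positive integer $b=O(k/\ell)$ that does not depend on $Z$.

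For every pair $(z,i)$, apply Lemma 6 with this $b$ and with $s=O(\ell)$, and enumerate the cheap sets $I$ by backtracking. For each $I$, create the cell with vertex set $U_I$, with the inequalities of $\mathcal S_z$ and $\mathcal S_{z,i}$, and with the groups in $I$ as marked sets. There are at most $b=O(\sqrt k)$ marked sets. Restricting the bags to $U_I$ gives width at most $2s+b=O(\ell)$. The number of cells is at most $M_1M_2(8e)^b$, and each is built in time $k^{O(1)}n$.

For its own pair $(z,i)$, the set $Z$ belongs to the cell of $I$ if and only if $I$ is exactly the set of groups that meet $Z$. This set is cheap, since $\gamma_{z,i}(Z)\le b$. So $Z$ belongs to exactly one cell. □

**Theorem 15** *Let $h$ be a constant, let $G$ be a $K_h$-minor-free graph on $n$ vertices, and let $P$ be any graph on $k$ vertices. The number $m$ of isomorphs can be computed deterministically in time $2^{O(k/\log k)}\cdot n$. All isomorphs can be listed in additional time $O(km)$.*

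*If $P$ has maximum degree $O(\log k)$ and its components have $O(\sqrt k)$ isomorphism types, then the first bound improves to $2^{O(\sqrt k\log k)}\cdot n$.*

*Proof:* Apply Theorem 14 with $\ell=\lceil\sqrt k\rceil$, which gives $2^{O(\sqrt k)}$ cells and bag size $w=O(\sqrt k)$. Compute $\sigma$ in time $k^{O(\sqrt k)}$ by trying all sets $S$. If it exceeds the bound of Lemma 3(a), then $P$ has a $K_h$-minor, and $m=0$.

Otherwise apply Theorem 4 to every cell. Each isomorph is counted, and listed, in exactly one cell. Counting takes total time $k^{O(\sqrt k)}\sigma^{O(1)}n$, and Lemma 3 gives both bounds. □

Graphs of bounded orientable or non-orientable genus exclude a fixed clique minor. So Theorem 15 improves both the counting and the listing theorem of [8], and it does not need an embedding.

## 7 Extensions and lower bounds

**Induced subgraphs and other problems** Theorem 15 also holds for induced isomorphs. At a node that forgets $v$, add all available edges at $v$ instead of an arbitrary subset.

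Theorem 14 gives complexity $2^{O(\sqrt k)}\cdot n$ for counting independent sets or matchings of size $k$. The standard dynamic programs for these problems have $2^{O(w)}k$ states per node, and it suffices to add the trace to each state.

For optimization problems the traces are not needed. Suppose a problem asks for a best solution on at most $k$ vertices, whose feasibility and value depend only on the (possibly weighted or directed) graph that these vertices induce. If it can be solved in time $2^{O(w)}k^{O(1)}n$ on decompositions of width $w$, then it can be solved in time $2^{O(\sqrt k)}\cdot n$ on $K_h$-minor-free graphs. Examples are Densest $k$-Subgraph and, using the rank-based method [6], Directed $k$-Path.

**Optimality of the covering theorem** The $\lfloor\sqrt k\rfloor\times\lfloor\sqrt k\rfloor$ grid shows that the width in Theorem 14 must be $\Omega(\sqrt k)$. For $\ell\le k/\log k$, the number of cells is also optimal, up to the constant in the exponent.

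**Proposition 16** *Suppose that every set of at most $k$ vertices of the $2\ell\times2\ell$ grid lies in one of $q$ subgraphs of treewidth at most $\ell$. Then $q\ge e^{k/(4\ell)}$.*

*Proof:* The grid has treewidth $2\ell$, and deleting a vertex lowers the treewidth by at most one. Deleting an edge also lowers it by at most one, but we only need the induced case, as in Theorem 14; so "subgraph" here means induced subgraph. Each of the $q$ subgraphs thus omits at least $\ell$ of the $4\ell^2$ vertices. It contains $k$ independent uniformly random vertices with probability at most $(1-1/(4\ell))^k\le e^{-k/(4\ell)}$. The union bound gives the claim. □

**Beyond excluded minors** A *layering* is an ordered partition of the vertices such that every edge joins equal or consecutive parts. A graph has *layered treewidth* at most $c$ if it has a layering and a tree decomposition in which every bag has at most $c$ vertices in each layer [11]. Bounded layered treewidth is another standard generalization of bounded genus. It keeps separators of size $O(\sqrt n)$ and the layer decomposition used in [14, 8]. Nevertheless, Theorem 15 is unlikely to extend to it.

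**Proposition 17** *There is a constant $c$ such that the following holds unless $\mathrm{FPT}=\mathrm{W}[1]$. For no computable, non-decreasing, unbounded function $f$ can Subgraph Isomorphism on hosts of layered treewidth at most $c$ be decided in time $2^{k/f(k)}n^{O(1)}$.*

*Proof:* We reduce from finding a $q$-clique in a graph with $N$ vertices, following the usual reduction to Grid Tiling [9]. Name these vertices by strings of $b=\lceil\log N\rceil$ bits.

The *positions* are the points of a rectangle with columns $-2q,\dots,2q$ and rows $1,\dots,(2q+2)b$. For $1\le i,j\le q$, the *brick* $(i,j)$ consists of the positions in column $2(i-j)$ and rows $(i+j)b+1,\dots,(i+j+2)b$. Two bricks that differ by one in a single coordinate are two columns apart and share $b$ rows. The $b$ positions between them are *links*.

The pattern has a vertical path on each brick, and one vertex on each link, adjacent to its left and right neighbors. The host has two vertices on each link, called 0 and 1. On brick $(i,j)$ it has a separate copy of the path for every pair $(u,v)$ such that $u=v$ if $i=j$, and $uv$ is an edge if $i\ne j$. This copy is joined, row by row, to the link vertices that spell $u$ towards the bricks $(i,j\pm1)$. Towards the bricks $(i\pm1,j)$ it is joined to those that spell $v$.

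An embedding that preserves positions selects a pair $(u_i,v_j)$ on each brick $(i,j)$, where $u_i=v_i$. So such an embedding exists if and only if there is a $q$-clique.

To force positions to be preserved, add the same *frame* to both graphs. Start with a path that has one new vertex at each position, running through the columns in alternating directions. Join each of its vertices to all old vertices at the same position. Both graphs are still bipartite. Now add a new common neighbor for the ends of each edge of this path, and attach a $K_4$ at its first vertex and a $K_5$ at its last. In both graphs, the edges that lie in triangles are exactly those inside the frame. So every embedding restricts to an automorphism of the frame, which fixes the path pointwise. It therefore preserves the positions of the old vertices.

Place each remaining frame vertex at the position of one of its neighbors on the path, and use the rows as layers. Take a path of bags, one per column, containing the frame and link vertices in that column and the two adjacent ones. For each copy of a brick, attach a leaf bag that adds this copy to the bag of its column. Every bag has a bounded number of vertices in each row.

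We have $k=O(q^2\log N)$ and $n=(qN)^{O(1)}$. If $f(k)\ge q^2$, then $2^{k/f(k)}=N^{O(1)}$. Otherwise $k$ is bounded by a computable function of $q$. So an algorithm as in the statement would make Clique fixed parameter tractable. □

# References

[1] *After ETH: Subexponential parameterized algorithms for undirected paths and cycles*, preprint, arXiv:2612.13406, 2026.

[2] O. Amini, F. V. Fomin, and S. Saurabh, *Counting subgraphs via homomorphisms*, SIAM J. Discrete Math., 26 (2012).

[3] L. Babai, *Graph isomorphism in quasipolynomial time*, in STOC 2016.

[4] M. Bentert, F. V. Fomin, and P. A. Golovach, *A framework for parameterized subexponential-subcubic-time algorithms for weighted problems in planar graphs*, arXiv:2604.00891, 2026.

[5] P. Biswal, J. R. Lee, and S. Rao, *Eigenvalue bounds, spectral partitioning, and metrical deformations via flows*, J. ACM, 57 (2010).

[6] H. L. Bodlaender, M. Cygan, S. Kratsch, and J. Nederlof, *Deterministic single exponential time algorithms for connectivity problems parameterized by treewidth*, Inform. and Comput., 243 (2015).

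[7] H. L. Bodlaender, J. Nederlof, and T. C. van der Zanden, *Subexponential time algorithms for embedding $H$-minor free graphs*, in ICALP 2016.

[8] P. Bonsma, *Surface split decompositions and subgraph isomorphism in graphs on surfaces*, in STACS 2012; arXiv:1109.4554.

[9] M. Cygan, F. V. Fomin, Ł. Kowalik, D. Lokshtanov, D. Marx, M. Pilipczuk, M. Pilipczuk, and S. Saurabh, *Parameterized algorithms*, Springer, 2015.

[10] F. Dorn, *Planar subgraph isomorphism revisited*, in STACS 2010.

[11] V. Dujmović, P. Morin, and D. R. Wood, *Layered separators in minor-closed graph classes with applications*, J. Combin. Theory Ser. B, 127 (2017).

[12] Z. Dvořák, *Baker game and polynomial-time approximation schemes*, in SODA 2020.

[13] Z. Dvořák and J.-S. Sereni, *On fractional fragility rates of graph classes*, arXiv:1907.12634, 2019.

[14] D. Eppstein, *Subgraph isomorphism in planar graphs and related problems*, J. Graph Algorithms Appl., 3 (1999).

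[15] F. V. Fomin, D. Lokshtanov, D. Marx, M. Pilipczuk, M. Pilipczuk, and S. Saurabh, *Subexponential parameterized algorithms for planar and apex-minor-free graphs via low treewidth pattern covering*, SIAM J. Comput., 51 (2022).

[16] G. N. Frederickson, *Fast algorithms for shortest paths in planar graphs, with applications*, SIAM J. Comput., 16 (1987).

[17] N. Garg and J. Könemann, *Faster and simpler algorithms for multicommodity flow and other fractional packing problems*, SIAM J. Comput., 37 (2007).

[18] J. Hodor, H. La, P. Micek, and C. Rambaud, *Centered colorings and weak coloring numbers in minor-closed graph classes*, arXiv:2603.13097, 2026.

[19] P. Klein, S. A. Plotkin, and S. Rao, *Excluded minors, network decomposition, and multicommodity flow*, in STOC 1993.

[20] W. Mader, *Homomorphieeigenschaften und mittlere Kantendichte von Graphen*, Math. Ann., 174 (1967).

[21] D. Marx, M. Pilipczuk, and M. Pilipczuk, *Pattern-sparse tree decompositions in $H$-minor-free graphs*, arXiv:2603.29825, 2026.

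[22] J. Nederlof, *Detecting and counting small patterns in planar graphs in subexponential parameterized time*, in STOC 2020.
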